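\documentclass[10pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\F}{\mathbb{F}_2}
\newcommand{\Pol}{\mathcal{P}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\sign}{sign}

\begin{document}
\title{Representing Semi-Algebraic Sets by Few Polynomials\\ of Polynomially Bounded Degree}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
By the theorem of Br\"ocker and Scheiderer, every system of strict polynomial
inequalities in $d$ variables is equivalent to a system of $d$ such inequalities.
We show that the cost in degree is polynomial in all parameters, the dimension
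included. If the degrees of the given polynomials add up to $\delta$, then $d$
inequalities of degree $O(d^6\delta\log^4\delta)$ suffice. This is optimal up to a
factor polynomial in $d$ and $\log\delta$. We also show that every basic closed set
is represented by $2d(d+1)$ polynomials, and that membership in an arbitrary
semi-algebraic set is decided by $d+O(\log d)$ sign tests, in both cases with
degrees polynomial in $d$ and $\delta$. The proofs rest on a normal form in which
any system of inequalities behaves like the facet inequalities of a simple polytope.
\end{abstract}

\noindent\emph{2020 Mathematics Subject Classification:} Primary 14P10; Secondary 52B11, 11E25, 68Q25

\smallskip
\noindent\emph{Key words and phrases:} decision tree, degree bound, elementary symmetric
polynomial, semi-algebraic set, sum of squares, theorem of Br\"ocker and Scheiderer

\section{Introduction}

Throughout, $x=(x_1,\dots,x_d)$ ranges over $\R^d$, the symbol $\log$ means the binary
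logarithm, and all constants hidden in the $O$-notation are absolute. In particular,
they do not depend on $d$. We fix polynomials $f_1,\dots,f_m\in\R[x]$ and an integer
$\delta\ge2$ with
\[
  \deg f_1+\dots+\deg f_m\le\delta .
\]
These polynomials \emph{represent} the basic open set and the basic closed set
\[
  S_0:=\{f_1>0,\dots,f_m>0\}\qquad\text{and}\qquad S:=\{f_1\ge0,\dots,f_m\ge0\}.
\]
Br\"ocker and Scheiderer proved that, however large $m$ may be, $S_0$ can be represented
by $d$ polynomials and $S$ by $d(d+1)/2$ polynomials, and that neither number can be
lowered in general; see \cite{Br,Sch} and \cite[\S6.5, \S10.4]{BCR}.

Gr\"otschel and Henk \cite{GH} proposed to use such short representations for the
polytopes of combinatorial optimization. As Averkov and Henk point out \cite{AH}, this
requires control of the degrees. In that setting the dimension grows with the problem,
so the dependence on $d$ matters as much as the dependence on $\delta$. The earlier
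results closest to this question are the following.
\begin{itemize}
\item Mah\'e \cite{Ma} proved the theorem of Br\"ocker and Scheiderer by means of Pfister
forms and the theorem of Tsen and Lang, removing one inequality at a time. Degree bounds
for this kind of reduction were studied by Bur\'esi and Mah\'e \cite{BM}.
\item Representations of $d$-polytopes by $2d-1$ polynomials were constructed in
\cite{BGH}. The optimal number $d$ was reached for polygons by Bernig \cite{Be}, for
simple polytopes by Averkov and Henk \cite{AH}, and for all polytopes by Averkov and
Br\"ocker \cite{AB}.
\item If $S$ is bounded and at most $n$ of the $f_j$ vanish at any point of $S$, then
$n+1$ polynomials representing $S$ can be constructed \cite{Av,AB}.
\end{itemize}
In the last two groups of results the degrees depend on metric properties of the set, and
the constructions give no bound in terms of $d$ and $\delta$; see \cite[Section~1]{AB}.
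For general basic sets we know of no published bound that is polynomial in $d$ and
$\delta$. Our main result provides one.

\begin{theorem}\label{thm:open}
There are polynomials $p_1,\dots,p_d$ of degree $O(d^6\delta\log^4\delta)$ such that
\[
  S_0=\{p_1>0,\dots,p_d>0\}.
\]
\end{theorem}

Degree $\delta/d$ is necessary already for interiors of polytopes; see
Section~\ref{sec:ex}. For closed sets we obtain polynomial degrees with a number of
inequalities that is optimal up to a constant factor.

\begin{theorem}\label{thm:closed}
Let $0<\eps\le1$. Then $S$ can be represented by $(d+1)\lceil d(1+1/\eps)\rceil$
polynomials of degree $O(d^4\delta\log^3\delta+d\,\delta^{1+\eps})$.
\end{theorem}

For $\eps=1$ these are $2d(d+1)$ polynomials. We make no claim about the degrees needed
with exactly $d(d+1)/2$ of them.

The third result concerns sets that need not be basic. A \emph{decision tree} is a rooted
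tree in which every inner node carries a polynomial $p$ and branches according to
$\sign p(x)\in\{-1,0,1\}$, and every leaf is labelled ``yes'' or ``no''. It \emph{decides}
the set of points that are led to ``yes''. Its \emph{depth} is the largest number of
tests on a path.

\begin{theorem}\label{thm:tree}
Let $0<\eps\le1$, and let $A\subseteq\R^d$ be given by an arbitrary Boolean combination of
sign conditions on $f_1,\dots,f_m$. Then $A$ is decided by a tree of depth
$d+O(\log(2d/\eps))$ whose polynomials have degree
$O(d^{12}\delta^{1+\eps}\log^{10}\delta)$.
\end{theorem}

By Rabin's theorem \cite{Ra,MPR}, the orthant requires depth $d$ whatever the degrees.
Grigoriev \cite{Gr} reaches depth $O(d\log\delta)$ by testing products of the $f_j$.
Br\"ocker's results on unions of basic sets \cite{Br} give a depth that depends on $d$
alone, but they do not give explicit degrees.

For fixed $d,m,\delta,\eps$ the three theorems are first-order statements. Hence they hold
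over every real closed field.

We briefly describe the method. The construction in \cite{AH} applies the elementary
symmetric polynomials
\[
  \sigma_i(\beta):=\sum_{\#J=i}\ \prod_{k\in J}\beta_k
\]
to the facet inequalities of a simple polytope, and it works because at most $d$ of these
inequalities are active at any point. We show that every system can be made simple in a
uniform sense. Away from the zeros of the $f_j$, it is equivalent to $O(d\log\delta)$
inequalities $u_k/v_k>0$ such that, at each point of $S_0$, all but $d$ of the quotients
$u_k/v_k$ are close to $1$. To achieve this we prove a sum-of-squares identity of low degree
for any $d+1$ products of the $f_j$ (Proposition~\ref{prop:identity}). We then multiply
together, in a group algebra, the identities belonging to randomly chosen products
(Theorem~\ref{thm:normal}). Their degrees add up, whereas successive eliminations would
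multiply them.

Section~\ref{sec:ex} contains examples and the lower bound. Theorem~\ref{thm:open} is
proved in Section~\ref{sec:open}, and Theorems~\ref{thm:closed} and~\ref{thm:tree} in
Section~\ref{sec:general}. The theorem of Br\"ocker and Scheiderer is not used.

\section{Examples of short representations}\label{sec:ex}

Let $P$ be a $d$-polytope with $m$ facets, so that we can take $\delta=m$. If
$p_1,\dots,p_d$ represent the interior of $P$, then $p_1\cdots p_d$ vanishes on every facet,
and hence on $m$ distinct hyperplanes. Some $p_i$ therefore has degree at least $m/d$;
cf.\ \cite{GH}. If the vertices of $P$ lie in $\{0,1\}^d$, as for cut polytopes, then
$\log m\le d^2$. For these polytopes Theorem~\ref{thm:open} shows that the least possible
degree equals the number of facets up to a factor polynomial in $d$.

Next, let $f_1,\dots,f_{d+1}$ be the barycentric coordinates of a simplex. The $d$ quadratic
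inequalities
\begin{equation}\label{eq:simplex}
  f_{k+1}\cdot(f_1+\dots+f_k)>0\qquad(1\le k\le d)
\end{equation}
hold if and only if all $f_j$ are non-zero and have the same sign. The identity
$f_1+\dots+f_{d+1}=1$ excludes the negative sign, so \eqref{eq:simplex} represents the open
simplex.

The cone over a square is given by $f_{1,2}=x_3\pm x_1$ and $f_{3,4}=x_3\pm x_2$, and it is
not simple at its apex. Here we have
\begin{equation}\label{eq:cone}
  (2x_3)^2=f_1f_3+f_1f_4+f_2f_3+f_2f_4 .
\end{equation}
All five terms tend to zero at the apex, but none of them ever exceeds the sum of the others
in absolute value. This absence of a dominant term is the property from which we shall
derive simplicity.

Finally, $x_1$ and $x_1^2x_2$ represent the open quadrant, while the corresponding non-strict
inequalities admit an additional ray. The polynomials of Theorem~\ref{thm:open} may have such
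superfluous zeros too. For this reason closed sets need a further argument.

\section{The proof for open sets}\label{sec:open}

\subsection{Preliminaries}

If $\delta\le d$, then at most $d$ of the $f_j$ are non-constant, and all three theorems are
trivial. We may also append copies of the constant $1$ to the system. From now on we
therefore assume
\[
  \delta\ge d+1\qquad\text{and}\qquad m\ge d+1 .
\]
We put $\Phi:=f_1\cdots f_m$ and $\Omega:=\{\Phi\ne0\}$. Vectors $I\in\F^m$ are identified with
subsets of $\{1,\dots,m\}$, and $f_I:=\prod_{j\in I}f_j$. Thus $f_0=1$, $\deg f_I\le\delta$, and
\begin{equation}\label{eq:prod}
  f_If_J=f_{I+J}\,f_{I\cap J}^2 .
\end{equation}
For $x\in\Omega$ let $\chi(x)\in\F^m$ be the set of all $j$ with $f_j(x)<0$. Then
$\sign f_I(x)=(-1)^{\chi(x)\cdot I}$.

We write $\Pol_n$ for the space of real polynomials of degree at most $n$, so that
$\dim\Pol_n\le(e(n+d)/d)^d$, and $\Sigma$ for the set of sums of squares in $\R[x]$. For
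$p,q\in\Sigma$ the notation $p\preceq q$ means that $cq-p\in\Sigma$ for some real $c>0$. This
relation is transitive and compatible with sums and products. By Lagrange's identity,
\begin{equation}\label{eq:span}
  q^2\preceq q_1^2+\dots+q_r^2\qquad\text{whenever $q$ lies in the linear span of $q_1,\dots,q_r$.}
\end{equation}

Let $W$ be an $M$-dimensional vector space over $\F$ with dual space $W^*$. The Fourier
transform of a probability measure $\mu$ on $W$ and its inversion are given by
\[
  \hat\mu(\gamma)=\sum_{I\in W}(-1)^{\gamma(I)}\mu(I),\qquad
  \mu(I)=2^{-M}\sum_{\gamma\in W^*}(-1)^{\gamma(I)}\hat\mu(\gamma).
\]

We shall use three standard results.
\begin{itemize}
\item \emph{Warren's bound} \cite{Wa,PR}. Any $n\ge1$ polynomials of degree at most $k\ge1$
take at most $(O(nk))^d$ sign vectors on $\R^d$, zero signs included.
\item \emph{Borel's fixed point theorem} \cite[Theorem~10.4]{Bo}. A connected solvable linear
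algebraic group acting on a non-empty complex projective variety has a fixed point.
\item \emph{Hoeffding's inequality} \cite{Ho}. If $R$ independent trials each succeed with
probability at least $1/4$, then fewer than $R/8$ of them succeed with probability at most
$e^{-R/32}$.
\end{itemize}

\subsection{Auxiliary statements on sums of squares}

For a subspace $K\subseteq\Pol_n$, let $K^{[2]}\subseteq\Pol_{2n+\delta}$ be the span of all
products $qq'g$ with $q,q'\in K$ and $g\in\Pol_\delta$. Codimensions are taken in $\Pol_n$ and
$\Pol_{2n+\delta}$, respectively. The reduction to monomial subspaces in the next proof is a
known device; see \cite{BC,Vi}.

\begin{lemma}\label{lem:doubling}
Let $\varrho:=2+(\delta+d)/n$. Then $\codim K^{[2]}\le\varrho^d\codim K$.
\end{lemma}

\begin{proof}
We pass to complex coefficients and homogenize with a variable $x_0$. In the Grassmannian of
subspaces of a given codimension, those $K$ for which $\codim K^{[2]}$ is maximal form a closed
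set that is invariant under $GL_{d+1}(\C)$. By Borel's theorem we may assume that $K$ is fixed
by all invertible substitutions $x_i\mapsto\sum_{j\ge i}c_{ij}x_j$. The diagonal substitutions
show that $K$ is spanned by monomials. The substitutions $x_0\mapsto x_0+cx_j$ then show that,
in inhomogeneous notation,
\[
  D:=\{\alpha\in\N_0^d:\ |\alpha|\le n,\ x^\alpha\notin K\}
\]
is a down-set for the coordinatewise order. We have $\#D=\codim K$.

Put $\psi(t):=\min\{\lfloor t/2\rfloor,\lfloor(t+1)/\varrho\rfloor\}$ for $t\in\N_0$, and apply
$\psi$ to vectors coordinatewise. Let $|\nu|\le2n+\delta$ and $\alpha:=\psi(\nu)$. Then
$2\alpha\le\nu$ and $|\alpha|\le(2n+\delta+d)/\varrho=n$. Choose a maximal pair
$\beta,\beta'\ge\alpha$ subject to $|\beta|,|\beta'|\le n$ and $\beta+\beta'\le\nu$. Either
$\beta+\beta'=\nu$ or $|\beta|=|\beta'|=n$, and in both cases $|\nu-\beta-\beta'|\le\delta$. If
$\alpha\notin D$, then $x^\beta,x^{\beta'}\in K$, and so $x^\nu\in K^{[2]}$. Hence
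$\codim K^{[2]}\le\#\psi^{-1}(D)$.

For $a\in\N_0$ we have $\psi(t)<a$ if and only if $t<2a$ or $t+1<\varrho a$. These $t$ form an
initial segment with at most $\varrho a$ elements. Thus the preimage of a finite down-set under
$\psi$, applied in a single coordinate, is a down-set that is at most $\varrho$ times as large.
Treating the coordinates in turn, we get $\#\psi^{-1}(D)\le\varrho^d\,\#D$.
\end{proof}

We now show that identities like \eqref{eq:cone} always exist. Over the field $\R(x)$ this is a
classical consequence of the theorem of Tsen and Lang \cite{La} and the theory of Pfister forms,
and it underlies Mah\'e's proof \cite{Ma}. We need low degree together with positivity on the
whole of $\Omega$. To get both, we iterate the Tsen--Lang dimension count at a fixed degree.

\begin{proposition}\label{prop:identity}
Let $U\subseteq\F^m$ be a subspace of dimension $d+1$. Then there are $s_I\in\Sigma$, $I\in U$,
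of degree $O(d\,\delta\log\delta)$ which are positive on $\Omega$ and satisfy
\begin{equation}\label{eq:identity}
  s_0=\sum_{I\in U\setminus\{0\}}f_Is_I .
\end{equation}
\end{proposition}

\begin{proof}
In this proof $I$ and $J$ range over $U\setminus\{0\}$. Let $\mathcal T(l)$ be the convex cone of
all sums $\sum_If_It_I$ with $t_I\in\Sigma$ and $\deg(f_It_I)\le l$. Real and imaginary parts of
complex polynomials are taken coefficientwise, and
$|q|^2:=(\operatorname{Re}q)^2+(\operatorname{Im}q)^2$.

\emph{Step 1: a sequence of subspaces.} Let $n:=4d\delta$. For a family $y=(y_I)_I$ of complex
polynomials of degree at most $n$, put $Q(y):=\sum_If_Iy_I^2$. Set $K_0:=\{0\}$. Given
$K_j\subseteq\Pol_n$, let $Y_j$ be the set of all $y$ with $Q(y)\in K_j^{[2]}\otimes\C$. Let
$K_{j+1}$ be spanned by the real and imaginary parts of all $y_I$ with $y\in Y_j$.

Let $L$ be a complement of $K_{j+1}$ in $\Pol_n$. By construction, $y=0$ is the only element of
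$Y_j$ with all components in $L\otimes\C$. On the other hand, $Y_j$ is defined by
$\codim K_j^{[2]}$ homogeneous quadratic equations, and a homogeneous system with more complex
unknowns than equations has a non-zero solution. Together with Lemma~\ref{lem:doubling} this gives
\[
  (2^{d+1}-1)\codim K_{j+1}\le\codim K_j^{[2]}\le\Bigl(2+\frac1{2d}\Bigr)^d\codim K_j
  \le2^de^{1/4}\codim K_j .
\]
Since $\frac23e^{1/4}<\frac78$, we get $\codim K_{j+1}\le\frac78\codim K_j$. Consequently
$K_k=\Pol_n$ for some $k=O(\log\dim\Pol_n)=O(d\log\delta)$.

\emph{Step 2: passing from $K_j$ to $K_{j+1}$.} Let $\kappa_j$ be the sum of the squares of a basis
of $K_j$, with $\kappa_0=0$ and with the monomial basis for $K_k$. Let $\omega$ be the sum of the
squares of all monomials of degree at most $\delta$. By \eqref{eq:span} and the equality
$1+f_I^2+2f_I=(1+f_I)^2$, there is a positive scalar multiple $\rho$ of $\omega$ such that
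$\rho+f_I\in\Sigma$ for all $I$. For $y\in Y_j$ define
\begin{gather*}
  a:=\sum_If_I|y_I|^2,\qquad b:=\sum_If_I^2|y_I|^2,\\
  G:=2b\sum_If_I(\rho+f_I)|y_I|^2+2\rho^2\sum_{I\ne J}f_If_J\bigl(\operatorname{Im}(y_I\bar y_J)\bigr)^2,
\end{gather*}
where the last sum is over ordered pairs. By \eqref{eq:prod} we have $G\in\mathcal T(4n+6\delta)$.
The formula $|z|^2-\operatorname{Re}(z^2)=2(\operatorname{Im}z)^2$, applied to $z=y_I\bar y_J$, yields
\begin{equation}\label{eq:G}
  G=2b(\rho a+b)+\rho^2\bigl(a^2-|Q(y)|^2\bigr)=b^2+(b+\rho a)^2-\rho^2|Q(y)|^2 .
\end{equation}
As $y\in Y_j$, relation \eqref{eq:span} gives $|Q(y)|^2\preceq\omega\kappa_j^2$.

Choose $y^1,\dots,y^r\in Y_j$ such that the real and imaginary parts of their components span
$K_{j+1}$, and let $b_i$ and $G_i$ be the corresponding polynomials. From
$\Phi^2\preceq\omega f_I^2$ and \eqref{eq:span} we get $\Phi^2\kappa_{j+1}\preceq\omega\sum_ib_i$,
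and hence $\Phi^4\kappa_{j+1}^2\preceq\omega^2\sum_ib_i^2$. Let $T_j\in\mathcal T(4n+10\delta)$ be a
sufficiently large scalar multiple of $\omega^2\sum_iG_i$. Then \eqref{eq:G} shows that
\begin{equation}\label{eq:step}
  T_j+c\,\omega^5\kappa_j^2-\Phi^4\kappa_{j+1}^2\in\Sigma
\end{equation}
for all large $c>0$. We fix one $c$ that works for all $j<k$.

\emph{Step 3: summation.} Multiply \eqref{eq:step} by $\Phi^{4j}(c\,\omega^5)^{k-1-j}$ and add over
$0\le j<k$. The terms containing $\kappa_1,\dots,\kappa_{k-1}$ cancel. Since $\kappa_0=0$ and
$\kappa_k^2-1\in\Sigma$, we obtain
\begin{equation}\label{eq:sdp}
  T=\sum_If_It_I\in\mathcal T(4n+10k\delta)\qquad\text{with}\qquad T-\Phi^{4k}\in\Sigma .
\end{equation}
In particular, $T$ belongs to $\Sigma$ and is positive on $\Omega$. With $g:=\sum_If_I$, the
polynomials $s_I:=(1+g^2)t_I+T$ and $s_0:=(1+g+g^2)T$ have the required properties.
\end{proof}

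Condition \eqref{eq:sdp} is a semidefinite feasibility problem of size $\delta^{O(d)}$. Apart from
solving such problems, the construction of $p_1,\dots,p_d$ below uses only random subspaces of
$\F^m$ and explicit formulas.

\subsection{Normal form theorem}

\begin{theorem}\label{thm:normal}
There are a subspace $W\subseteq\F^m$ of dimension $M$, where $d+1\le M=O(d\log\delta)$, and
polynomials $h_I$, $I\in W$, of degree $O(d^3\delta\log^2\delta)$ such that the following
statements hold for every $x\in\Omega$.
\begin{enumerate}[I.]
\item $\sign h_I(x)=\sign f_I(x)$ for all $I\in W$.
\item The signs of the $h_I(x)$ determine $\chi(x)$. They are all positive if and only if $x\in S_0$.
\item The probability measure $\mu_x(I):=|h_I(x)|/\sum_{J\in W}|h_J(x)|$ satisfies
$\hat\mu_x\ge0$, and
\[
  \Gamma_x:=\{\gamma\in W^*:\ \hat\mu_x(\gamma)>e^{-8M}\}
\]
spans a subspace of dimension at most $d$.
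\end{enumerate}
\end{theorem}

\begin{proof}
The choice of $W$ follows the idea of separating sign vectors by products, as in \cite{Gr}. At most
$\delta$ of the $f_j$ are non-constant. By Warren's bound, the set $E:=\chi(\Omega)\cup\{0\}$ has
$\delta^{O(d)}$ elements. For distinct $\chi,\chi'\in E$, a uniformly random $I\in\F^m$ satisfies
$\chi\cdot I\ne\chi'\cdot I$ with probability $1/2$. Hence some $\lfloor2\log\#E\rfloor+1$ vectors
separate all pairs. Let $W$ be their span, enlarged to dimension $d+1$ if necessary. Then Part~II
will follow from Part~I.

Call a $(d+1)$-dimensional subspace $U\subseteq W$ \emph{transversal} to linearly independent
$\gamma_0,\dots,\gamma_d\in W^*$ if these forms have no common zero in $U\setminus\{0\}$. A uniformly
random $U$ is transversal to a given tuple with probability at least $\prod_{i\ge1}(1-2^{-i})>1/4$.
Put $R:=64(d+1)M$. There are at most $2^{(d+1)M}<e^{R/32}$ tuples. By Hoeffding's inequality we can
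fix $U_1,\dots,U_R$ such that at least $R/8$ of them are transversal to each tuple. Together they
span $W$, since a non-zero form vanishing on all of them could be extended to a tuple to which none
of them is transversal.

Let $s_{r,I}$, $I\in U_r$, be the polynomials given by Proposition~\ref{prop:identity} for $U_r$. We
work in the group algebra of $W$ over $\R[x]$, whose basis elements multiply by $[I][J]=[I+J]$, and
define the $h_I$ by
\[
  \sum_{I\in W}h_I[I]:=\prod_{r=1}^R\Bigl(\sum_{I\in U_r}f_Is_{r,I}[I]\Bigr)^2 .
\]
Their degrees are $O(Rd\,\delta\log\delta)=O(d^3\delta\log^2\delta)$. Fix $x\in\Omega$. Every term
contributing to $h_I(x)$ has the sign $(-1)^{\chi(x)\cdot I}$, and there is at least one such term
because the $U_r$ span $W$. This proves Part~I.

Let $\mu_r$ be the probability measure on $U_r$ proportional to $|f_I(x)s_{r,I}(x)|$, and let
$\nu_r:=\mu_r*\mu_r$. As no cancellation occurs, $\mu_x=\nu_1*\dots*\nu_R$. By \eqref{eq:identity},
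no value of $\mu_r$ exceeds $1/2$. Therefore $\nu_r(0)=\sum_I\mu_r(I)^2\le1/2$. Moreover,
\[
  0\le\hat\mu_r(\gamma)^2=\hat\nu_r(\gamma)=1-2\nu_r\{\gamma=1\}\le\exp\bigl(-2\nu_r\{\gamma=1\}\bigr).
\]
In particular, $\hat\mu_x=\prod_r\hat\nu_r\ge0$. Let $\gamma_0,\dots,\gamma_d$ be linearly
independent. If $U_r$ is transversal to them, then $\sum_i\nu_r\{\gamma_i=1\}\ge1-\nu_r(0)\ge1/2$,
and so $\prod_i\hat\nu_r(\gamma_i)\le e^{-1}$. It follows that
\[
  \prod_{i=0}^d\hat\mu_x(\gamma_i)\le e^{-R/8}=\bigl(e^{-8M}\bigr)^{d+1}.
\]
Thus the $\gamma_i$ cannot all lie in $\Gamma_x$, which proves Part~III.
\end{proof}

We fix subspaces $\{0\}=V_0\subset V_1\subset\dots\subset V_M=W$ with $\dim V_k=k$, and call the
sets $B_k:=V_k\setminus V_{k-1}$ the \emph{blocks}.

\subsection{Symmetric polynomials and conclusion}

The next lemma is a robust form of the observation, used in \cite{Be,AH,AB}, that $d$ elementary
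symmetric polynomials control the signs of $d$ numbers. For $\beta\in\R^M$ we put
$\theta:=1/(18M^3)$ and
\[
  \pi_0(\beta):=d+\frac12-\sum_{k=1}^M\frac{\beta_k^2}{\beta_k^2+\theta},\qquad
  \pi_i(\beta):=1+3d\,\sigma_i(\beta)\quad(1\le i\le d).
\]

\begin{lemma}\label{lem:sym}
The following statements hold.
\begin{enumerate}[I.]
\item If all $\beta_k$ are non-negative and at most $d$ of them exceed $1/(9M^2)$, then
$\pi_i(\beta)\ge1/4$ for $0\le i\le d$.
\item If $\pi_i(\beta)>0$ for $0\le i\le d$, then $\beta_k>-1$ for all $k$.
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{I.} The sum in $\pi_0$ is at most $d+M/(81M^4\theta)=d+2/9$, and $\pi_i\ge1$ for $i\ge1$.

\emph{II.} Let $J:=\{k:\beta_k^2\ge(2d+1)\theta\}$. Each $k\in J$ contributes at least
$(d+\frac12)/(d+1)$ to the sum in $\pi_0$, so $\#J\le d$. Since $2d+1<2M$, we have
$|\beta_k|<1/(3M)$ for $k\notin J$. The coefficients of the power series
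$\prod_{k\notin J}(1+\beta_kt)^{-1}=\sum_lc_lt^l$ therefore satisfy $c_0=1$ and $|c_l|\le3^{-l}$.
Hence the partial sums $C_r(t):=\sum_{l\le r}c_lt^l$ lie in $[\frac12,\frac32]$ for $0\le t\le1$.
We multiply this series by $\prod_{k=1}^M(1+\beta_kt)$ and compare coefficients up to degree $d$.
As $\#J\le d$ and $\sigma_i(\beta)>-1/(3d)$, we find that for $0\le t\le1$
\[
  \prod_{k\in J}(1+\beta_kt)=C_d(t)+\sum_{i=1}^d\sigma_i(\beta)\,t^iC_{d-i}(t)
  >\frac12-d\cdot\frac1{3d}\cdot\frac32=0 .
\]
An entry $\beta_k\le-1$ would have $k\in J$ and would give the root $t=-1/\beta_k\in(0,1]$.
\end{proof}

\begin{proposition}\label{prop:d+1}
There are polynomials $g_0,\dots,g_d$ of degree $O(d^4\delta\log^3\delta)$ which are all positive
on $S_0$ and of which at least one is negative at each point of $\Omega\setminus S_0$.
\end{proposition}

\begin{proof}
For $1\le k\le M$ put
\[
  u_k:=\sum_{I\in B_k}h_I,\qquad v_k:=\sum_{I\in V_{k-1}}h_I,\qquad \beta_k:=\frac{v_k}{u_k}-1 .
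\]
Pick $I_k\in B_k$, and let $u:=u_1\cdots u_M$ and $q:=\frac18\theta^M(h_{I_1}\cdots h_{I_M})^2$.
We define
\[
  g_0:=u^2\,\pi_0(\beta)\prod_{k=1}^M(\beta_k^2+\theta)-q,\qquad
  g_i:=u^2\,\pi_i(\beta)-q\quad(1\le i\le d).
\]
All denominators cancel, and each $g_i$ is a polynomial of degree at most $2M$ in the $h_I$. This
gives the degree bound.

Let $x\in S_0$. Fourier inversion gives
$\mu_x(V_k)=2^{k-M}\sum_{\gamma\in V_k^\perp}\hat\mu_x(\gamma)$, and hence
\[
  \xi_k:=\frac{v_k(x)-u_k(x)}{v_k(x)+u_k(x)}=\frac{2\mu_x(V_{k-1})-\mu_x(V_k)}{\mu_x(V_k)}
  =\frac{\sum_{\gamma\in V_{k-1}^\perp\setminus V_k^\perp}\hat\mu_x(\gamma)}
        {\sum_{\gamma\in V_k^\perp}\hat\mu_x(\gamma)}\ge0 .
\]
The last denominator is at least $\hat\mu_x(0)=1$. Forms taken from distinct sets
$V_{k-1}^\perp\setminus V_k^\perp$ are linearly independent, so $\Gamma_x$ meets at most $d$ of
these sets. For the remaining $k$ we have $\xi_k\le2^Me^{-8M}\le e^{-7M}$, and thus
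\[
  \beta_k(x)=\frac{2\xi_k}{1-\xi_k}\le4e^{-7M}\le\frac1{9M^2}.
\]
Furthermore, $\beta_k(x)\ge0$ and $0<h_{I_k}(x)\le u_k(x)$ for all $k$. Lemma~\ref{lem:sym}.I now
yields $g_i(x)\ge\frac14\theta^Mu(x)^2-q(x)>0$ for $0\le i\le d$.

Let $x\in\Omega\setminus S_0$. Then $q(x)>0$. If $u(x)=0$, then $g_1(x)=-q(x)<0$, because
$u\,\pi_1(\beta)$ is a polynomial. Suppose that $u(x)\ne0$. By Theorem~\ref{thm:normal} there is a
least $k$ such that the form $I\mapsto\chi(x)\cdot I$ does not vanish on $V_k$. This form equals $0$
on $V_{k-1}$ and $1$ on $B_k$. Hence $v_k(x)>0>u_k(x)$, and so $\beta_k(x)<-1$. By
Lemma~\ref{lem:sym}.II we have $\pi_i(\beta(x))\le0$ for some $i$, and then $g_i(x)<0$.
\end{proof}

It remains to remove one inequality. We do this as for the simplex in Section~\ref{sec:ex}.

\begin{proof}[Proof of Theorem~\ref{thm:open}]
The polynomials $(f_1',\dots,f_{d+1}'):=(\Phi^2g_0,g_1,\dots,g_d)$ represent $S_0$. The sum of their
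degrees is bounded by some $\delta'=O(d^5\delta\log^3\delta)$ with $\delta'\ge\delta$, and
$\log\delta'=O(\log\delta)$ because $d<\delta$. We apply Proposition~\ref{prop:identity} to this
system with $U=\F^{d+1}$ and put
\[
  a_k:=\sum_{\max I=k}f_I's_I\qquad(1\le k\le d+1).
\]
On $S_0$ all $a_k$ are positive. If $x\notin S_0$ and $k$ is the first index with $f_k'(x)\le0$, then
$a_k(x)\le0$. So the $a_k$ represent $S_0$, and their sum $s_0$ is non-negative everywhere. Let
\[
  p_k:=a_{k+1}\cdot(a_1+\dots+a_k)\qquad(1\le k\le d).
\]
All $p_k(x)$ are positive if and only if the $a_k(x)$ are non-zero and have a common sign, and that
sign can only be positive. Hence $p_1,\dots,p_d$ represent $S_0$. Their degrees are
$O(d\,\delta'\log\delta')=O(d^6\delta\log^4\delta)$.
\end{proof}

\section{The proofs for closed and arbitrary sets}\label{sec:general}

\subsection{A lemma on zero patterns}

For $x\in\R^d$ let $Z(x):=\{j:f_j(x)=0\}$. For $Z\subseteq\{1,\dots,m\}$ let $f^Z$ be the system
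obtained by replacing each $f_j$ with $j\in Z$ by the constant $1$, and let
$\Phi_Z:=\prod_{j\notin Z}f_j$ be its product. The results of Section~\ref{sec:open}, applied to
$f^Z$, handle the points with $Z(x)=Z$. The following lemma allows us to combine these results for
different $Z$.

\begin{lemma}\label{lem:layers}
Let $0<\eps\le1$ and $L:=\lceil d(1+1/\eps)\rceil$. There are sets
$\R^d=X_0\supseteq X_1\supseteq\dots\supseteq X_L=\emptyset$ and polynomials
$w_{l,Z}\in\Phi_Z^2\,\Sigma$, for $0\le l<L$ and $Z\subseteq\{1,\dots,m\}$, of degree
$O(d\,\delta^{1+\eps})$ such that for every $x\in X_l$
\[
  w_{l,Z}(x)>0\quad\Longleftrightarrow\quad x\notin X_{l+1}\ \text{ and }\ Z(x)=Z .
\]
\end{lemma}

\begin{proof}
For $X\subseteq\R^d$ let $H(X,n)$ be the dimension of the space of restrictions of $\Pol_n$ to $X$.
Equivalently, it is the dimension of the span in $\Pol_n^*$ of the evaluations at points of $X$. We
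recall the standard growth estimate
\begin{equation}\label{eq:growth}
  (n+1)\,H(X,n+1)\le(n+d+1)\,H(X,n).
\end{equation}
To see it, take the standard monomials of degree at most $n$ of the ideal of $X$, for a graded
monomial order, and homogenize them to degree $n$. Their exponents form a set
$D_n\subseteq\N_0^{d+1}$ of size $H(X,n)$. Lowering a positive coordinate of an element of $D_{n+1}$
by one gives an element of $D_n$. Therefore
$\sum_{\alpha\in D_{n+1}}\sum_i\alpha_i\le\sum_{\alpha\in D_n}\sum_i(\alpha_i+1)$, which is
\eqref{eq:growth}.

Put $t:=(9\delta)^\eps$ and $n:=\lceil2d\delta t\rceil$. Then \eqref{eq:growth} implies
\begin{equation}\label{eq:growth2}
  H(X,n+\delta)\le e^{d\delta/n}H(X,n)\le(1+1/t)\,H(X,n).
\end{equation}
Given $X$, let $X^Z:=\{x\in X:Z(x)=Z\}$. Let $K^Z\subseteq\Pol_n$ consist of the polynomials that
vanish on $X^{Z'}$ for all $Z'\subsetneq Z$, and let $N^Z$ be the set of common zeros of $K^Z$ in
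$X^Z$. Put $X':=\bigcup_ZN^Z$. Let $w_Z$ be $\Phi_Z^2$ times the sum of the squares of a basis of
$K^Z$. Since $\Phi_Z$ vanishes on $X^{Z'}$ unless $Z'\subseteq Z$, the points of $X$ at which $w_Z$
is positive are exactly those of $X^Z\setminus X'$.

We claim that $H(X',n)\le H(X,n)/t$. First,
\begin{equation}\label{eq:upper}
  \sum_ZH(X^Z,n)\le H(X,n+\delta).
\end{equation}
This follows from a triangularity argument as in \cite{RBG}. For each $Z$, multiply $\Phi_Z$ by
$H(X^Z,n)$ polynomials from $\Pol_n$ that are independent on $X^Z$. If these products satisfied a
non-trivial linear relation on $X$, we could restrict it to $X^Z$ for an inclusion-maximal $Z$
occurring in it. Only the terms belonging to $Z$ would remain, a contradiction.

Second, we build up the span of the evaluations at points of $X$ by adding the sets $X^Z$ in order of
increasing $\#Z$. When $X^Z$ is added, the evaluations at points of $N^Z$ already lie in the span.
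Thus
\[
  H(X,n)\le\sum_Z\bigl(H(X^Z,n)-H(N^Z,n)\bigr)\le\sum_ZH(X^Z,n)-H(X',n).
\]
Together with \eqref{eq:upper} and \eqref{eq:growth2} this proves the claim.

Now put $X_{l+1}:=X_l'$, and let $w_{l,Z}$ be the polynomial $w_Z$ constructed for $X=X_l$. Since
$H(X_0,n)=\dim\Pol_n<(9\delta t)^d\le t^L$, we get $H(X_L,n)<1$. Hence $X_L$ is empty.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:closed}]
Let $g_0^Z,\dots,g_d^Z$ be the polynomials of Proposition~\ref{prop:d+1} for the system $f^Z$, and put
\[
  p_{l,i}:=\sum_Zw_{l,Z}\,g_i^Z\qquad(0\le l<L,\ 0\le i\le d).
\]
Their number and degrees are as stated. Let $x\in S$. For each $Z$, either $\Phi_Z(x)=0$ and so
$w_{l,Z}(x)=0$, or all members of $f^Z$ are positive at $x$ and so $g_i^Z(x)>0$. Hence all
$p_{l,i}(x)$ are non-negative. Now let $x\notin S$, say $x\in X_l\setminus X_{l+1}$, and let
$Z:=Z(x)$. No member of $f^Z$ vanishes at $x$, and at least one is negative. Thus $g_i^Z(x)<0$ for
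some $i$, and $p_{l,i}(x)=w_{l,Z}(x)\,g_i^Z(x)<0$.
\end{proof}

\subsection{Choice of weights}

For Theorem~\ref{thm:tree} we have to break ties between the values $|h_I(x)|$. Let
$\lambda=(\lambda_I)_{I\in W}$ be positive weights and let $\eta>0$. We call $x\in\Omega$
\emph{$(\lambda,\eta)$-separated} if every union $Y$ of one or two blocks contains an element $I$ with
\[
  \lambda_I|h_I(x)|\ge e^\eta\lambda_J|h_J(x)|\qquad\text{for all }J\in Y\setminus\{I\}.
\]
The use of exponentially distributed shifts in the next proof is borrowed from \cite{MPX}.

\begin{lemma}\label{lem:weights}
Let $0<\eps\le1$, $\Lambda:=M+1+\log\delta$ and $\eta:=\delta^{-\eps}/(4M^2\Lambda)$. There are a
power of two $C=O(d^2/\eps)$, depending only on $d$ and $\eps$, and weights
$\lambda^1,\dots,\lambda^C\in[1,2]^W$ such that each $x\in\Omega$ is $(\lambda^j,\eta)$-separated
for some $j$.
\end{lemma}

\begin{proof}
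Let $\lambda_I:=\exp(\zeta_I/\Lambda)$, where the $\zeta_I$ are independent exponential random
variables of mean $1$. The probability that $\lambda\notin[1,2]^W$ is at most
$2^{M-\Lambda}=1/(2\delta)$. Fix $x$ and $Y$. For all real $a$ and $b\ge0$ we have
$\Pr(\zeta_I\ge a+b)\ge e^{-b}\Pr(\zeta_I\ge a)$. Conditioning on the other variables, we see that
the probability that $\lambda_I|h_I(x)|$ is largest in $Y$ by a factor of at least $e^{2\eta}$ is at
least $e^{-2\eta\Lambda}$ times the probability that it is largest. Summing over $I\in Y$, we find
that some element of $Y$ has this margin with probability at least $1-2\eta\Lambda$. There are at most
$M^2$ sets $Y$. Hence, with probability at least $1-\delta^{-\eps}$, we have $\lambda\in[1,2]^W$ and
$x$ is $(\lambda,2\eta)$-separated.

Partition $\Omega$ into classes according to the signs of the polynomials $h_I^2-e^{2i\eta}h_J^2$,
where $I,J\in W$ and $i$ is an integer with $|i|\le1/\eta$. These are $\delta^{O(d)}$ polynomials of
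degree $\delta^{O(1)}$, so there are $\delta^{O(d^2)}$ classes by Warren's bound. Let
$\lambda\in[1,2]^W$. If one point of a class is $(\lambda,2\eta)$-separated, then all its points are
$(\lambda,\eta)$-separated. Indeed, for all $I,J$ the interval
$\ln(\lambda_J/\lambda_I)+[\eta,2\eta]$ contains one of the numbers $i\eta$.

Now pick one point from each class and draw $C$ independent copies of $\lambda$. The probability that
all copies fail for one of the chosen points is at most $\delta^{O(d^2)-\eps C}$. This is less than
$1$ for a suitable $C=O(d^2/\eps)$. Copies outside $[1,2]^W$ are then not needed, and we replace them
by the constant weight $1$.
\end{proof}

\subsection{Decision trees and conclusion}

We may assume $\eps\ge1/\log\delta$, since raising $\eps$ to this value changes $\delta^\eps$ by a
factor of at most $2$. Then $C=O(d^2\log\delta)$.

\begin{proposition}\label{prop:tree}
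Let $A$ be as in Theorem~\ref{thm:tree}. There is a tree with exactly $\log C+d+1$ tests on every
path, all of degree $O(d^{12}\delta^{1+\eps}\log^{10}\delta)$, such that a point $x\in\Omega$ lies in
$A$ if and only if its last test is positive.
\end{proposition}

\begin{proof}
\emph{Step 1: normalization.} Fix $\lambda\in[1,2]^W$ and put $y_I:=\lambda_Ih_I/h_0$. All functions
are evaluated at a point $x\in\Omega$, where $h_0>0$. By Theorem~\ref{thm:normal}.III and Fourier
inversion, $\mu_x(I)\le\mu_x(0)$ and $\mu_x(0)\ge2^{-M}$. If all forms in $\Gamma_x$ vanish at $I$,
then $\mu_x(0)-\mu_x(I)\le2e^{-8M}\le\mu_x(0)/2$. These $I$ form a subspace of dimension at least
$M-d$, and such a subspace meets at least $M-d$ blocks. Therefore
\begin{equation}\label{eq:y}
  0<|y_I|\le2\ \text{ for all $I$, and at least $M-d$ blocks contain an $I$ with }|y_I|\ge\tfrac12 .
\end{equation}

\emph{Step 2: guesses and scores.} A \emph{guess} $G=(I_1,\dots,I_M;\tau_1,\dots,\tau_{M-d})$ consists
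of one element from each block, listed in any order, and of signs $\tau_i=\pm1$. The number $N$ of
guesses is at most $2^{2M^2}$. The \emph{score} of $G$ is
\[
  a_G:=Y_1^2\cdots Y_M^2\,F,\qquad\text{where}\quad Y_r:=|y_{I_1}\cdots y_{I_r}|,\quad
  F:=\prod_{i=1}^{M-d}(1+\tau_iy_{I_i})^2 .
\]
It is a polynomial of degree $O(M^2)$ in the $y_I$. Let $G^*=(I_1^*,\dots;\tau_1^*,\dots)$ be obtained
by choosing from each block an element with largest $|y_I|$, listing these elements by decreasing
$|y_I|$, and setting $\tau_i^*:=\sign y_{I_i^*}$. Each of the quantities $Y_1,\dots,Y_M,F$ attains its
maximum at $G^*$. For $r\ge2$ the number $a_G|y_{I_r}|=a_GY_r/Y_{r-1}$ is also a product of positive
powers of these quantities. Consequently
\begin{equation}\label{eq:max}
  a_G\le a_{G^*}\qquad\text{and}\qquad a_G|y_{I_r}|\le a_{G^*}|y_{I_r^*}|\quad(2\le r\le M).
\end{equation}

Suppose that $x$ is $(\lambda,\eta)$-separated and $G\ne G^*$. If there is a first index $r$ with
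$I_r\ne I_r^*$, then $I_r^*$ maximizes $|y_I|$ over the union of the blocks of $I_r$ and $I_r^*$.
Hence $Y_r$ is at most $e^{-\eta}$ times its value at $G^*$. If only the signs differ, then by
\eqref{eq:y} the factor $F$ is at most $1/9$ times its value at $G^*$. In both cases
$a_G\le e^{-2\eta}a_{G^*}$.

Put $T:=\lceil\eta^{-1}\ln(4NC)\rceil$ and
\[
  b_G:=\frac{a_G^T}{\sum_{G'}a_{G'}^T},\qquad \Delta:=1-\sum_Gb_G^2 .
\]
At least two scores are positive, so $\Delta>0$. By \eqref{eq:max},
\[
  1-b_{G^*}\le\Delta\le2(1-b_{G^*}).
\]
If $x$ is $(\lambda,\eta)$-separated, it follows that $\Delta\le2Ne^{-2\eta T}<1/(2C)$.

\emph{Step 3: the tests.} Let $\Delta_j$ be the function $\Delta$ for the weight $\lambda^j$ of
Lemma~\ref{lem:weights}. Then $\sum_j1/\Delta_j>2C$ on $\Omega$. We split the indices $j$ into two
halves, test the sign of the difference of the two sums of $1/\Delta_j$, keep a half with largest sum,
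and repeat. After $\log C$ tests we hold an index $j$ with $1/\Delta_j>2$. From now on we use the
weight $\lambda^j$, for which $b_{G^*}>1/2$.

For $r=M-d+1,\dots,M$ we test the sign $\tau_r$ of $\sum_Gb_Ga_Gy_{I_r}$. By \eqref{eq:max}, the term
with $G=G^*$ outweighs all the others together. Hence $\tau_r=\sign y_{I_r^*}$.

Given these $d$ answers, put $c_G:=1$ if some $x'\in A\cap\Omega$ satisfies $\sign h_{I_i}(x')=\tau_i$
for all $1\le i\le M$, and $c_G:=-1$ otherwise. Here $\tau_1,\dots,\tau_{M-d}$ are taken from $G$. The
constants $c_G$ depend only on the node of the tree that has been reached. The vectors
$I_1^*,\dots,I_M^*$ form a basis of $W$. By Parts~I and~II of Theorem~\ref{thm:normal}, the signs of
the $h_{I_i^*}(x)$ thus determine the signs of all $f_j(x)$. So $c_{G^*}=1$ if and only if $x\in A$.
The last test is $\sum_Gc_Gb_G$, and its sign is $c_{G^*}$.

Every tested function is a quotient of two polynomials of degree $O(CTM^2)$ in the $h_I$, with a
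denominator that is positive on $\Omega$. We replace it by its numerator. Since
$T=O(d^5\delta^\eps\log^5\delta)$, the degree bound follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:tree}]
By Lemma~\ref{lem:layers}, the zero set of $\sum_{l'\le l}\sum_Zw_{l',Z}$ is $X_{l+1}$. A binary search
with $\lceil\log L\rceil$ tests therefore finds the index $l$ with $x\in X_l\setminus X_{l+1}$.

For each $Z$, let $A^Z$ be the set defined by the Boolean formula for $A$ after every $f_j$ with
$j\in Z$ has been replaced by $0$. It is given by sign conditions on $f^Z$, and it agrees with $A$ on
the points with $Z(x)=Z$. Apply Proposition~\ref{prop:tree} to $f^Z$ and $A^Z$. The resulting trees
all have the same shape. Let $p_\nu^Z$ be the polynomial at the node $\nu$ of the tree for $Z$. We
continue with one tree of this shape, which tests $\sum_Zw_{l,Z}\,p_\nu^Z$ at $\nu$. At
$x\in X_l\setminus X_{l+1}$ this polynomial has the same sign as $p_\nu^{Z(x)}$. Hence the last test
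is positive exactly when $x\in A$. The degrees are as stated, and the total depth is at most
\[
  \lceil\log L\rceil+\log C+d+1=d+O(\log(2d/\eps)).\qedhere
\]
\end{proof}

\end{document}
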